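\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,hyperref,enumitem}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calKbar}{\overline{\calK}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\hhat}{\widehat{h}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\setlist[enumerate]{label=\textup{(\Alph*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
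\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Integral preperiodic points over function fields of characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\calK$ be the function field of a curve over an algebraically closed field of characteristic zero, let $f \in \calK(z)$ be a non-isotrivial rational map of degree at least two, and let $\alpha \in \bbP^1(\calK)$ have infinite orbit. Given a preperiodic point $x \in \bbP^1(\calKbar)$, at how many places do $x$ and $\alpha$ have the same reduction? We show that, for each $s$, this number exceeds $s$ for all but finitely many $x$. This proves Ih's conjecture on integral preperiodic points over such fields, with no assumption on the local behavior of $\alpha$. We deduce it from a bound on intersection multiplicities, which also shows that Galois orbits of preperiodic points are equidistributed with respect to test functions having logarithmic singularities.
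\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $L$ be a number field or the function field of a curve, and let $f \in L(z)$ have degree $d \ge 2$. Write $f^n$ for the $n$th iterate of $f$. A point of $\bbP^1(\overline{L})$ is \textbf{preperiodic} if its forward orbit is finite, and \textbf{wandering} otherwise. A preperiodic point has \textbf{portrait} $(M,N)$ if it first enters a cycle after $M$ steps and that cycle has length $N$.

Let $\alpha \in \bbP^1(L)$ and $x \in \bbP^1(\overline{L})$. We say that $x$ \textbf{meets} $\alpha$ at a non-archimedean place $\frakp$ of $L$ if $x$ and $\alpha$ have the same reduction at some place of $L(x)$ above $\frakp$. If $S$ is a set of places and $x$ meets $\alpha$ at no place outside $S$, then $x$ is \textbf{$S$-integral relative to $\alpha$}.

\begin{ques}\label{ques:main}
Let $\alpha \in \bbP^1(L)$ be wandering, and let $S$ be a finite set of places of $L$. Are there only finitely many preperiodic points in $\bbP^1(\overline{L})$ which are $S$-integral relative to $\alpha$?
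\end{ques}

Ih conjectured that the answer is ``yes'' over number fields; see \cite[\S 3]{BIR}. We use the name \textbf{Ih's conjecture} also for the same assertion about non-isotrivial maps over function fields. Baker, Ih, and Rumely \cite{BIR} proved the conjecture for roots of unity and for torsion points of elliptic curves, Ih and Tucker \cite{IT} proved it for Chebyshev polynomials, and Ghioca \cite{Ghioca} proved a version for Drinfeld modules. Each of these results relies on an algebraic group. For arbitrary maps, Petsche \cite{Petsche} proved the conjecture when $\alpha$ lies in the Fatou set at every place, by an argument that also applies over function fields. The difficulty in general is that $\alpha$ may lie in a local Julia set, where preperiodic points accumulate.

Over function fields there is a closely related line of work on portraits. Ghioca, Nguyen, and Tucker \cite{GNT} used a form of the $abc$-theorem to show that, apart from two natural obstructions and finitely many exceptions, a wandering point has every portrait modulo some place. Doyle \cite{Doyle} found all of the exceptions for $z^d + t$. These theorems produce places at which $\alpha$ meets \emph{some} point of a given portrait. Question~\ref{ques:main} asks for such places for \emph{each Galois orbit}; that is, for each irreducible component of each dynatomic curve. For $z^2 + t$ the points of a given period form a single orbit \cite{Bousch}. For a general map little is known about the components, and the curves can be reducible \cite{Manes}. (See \cite{JXgon} for recent work on their genus and gonality.)

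In this article we prove Ih's conjecture over function fields of characteristic zero. From now on, $K$ is an algebraically closed field of characteristic zero, $B$ is a smooth projective curve over $K$, and $\calK := K(B)$. We identify places of $\calK$ with points of $B(K)$. A map is \textbf{isotrivial} if it is conjugate over $\calKbar$ to a map in $K(z)$.

\begin{thm}\label{thm:main}
Let $f \in \calK(z)$ be non-isotrivial of degree $d \ge 2$, and let $\alpha \in \bbP^1(\calK)$ be wandering. For each integer $s \ge 0$, only finitely many preperiodic points $x \in \bbP^1(\calKbar)$ meet $\alpha$ at $s$ or fewer places. In particular, for every finite set $S$ of places, only finitely many preperiodic points are $S$-integral relative to $\alpha$.
\end{thm}

\begin{rem}
The last assertion extends to $\alpha \in \bbP^1(\calKbar)$ on replacing $\calK$ by $\calK(\alpha)$. If $f \in K(z)$, then all preperiodic points are constant, so that assertion is obvious for nonconstant $\alpha$ and false for constant $\alpha$. Our proof is not effective, and it does not apply to number fields or in positive characteristic.
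\end{rem}

Theorem~\ref{thm:main} follows from a statement about multiplicities. For $x \in \bbP^1(\calKbar)$, let $Z(x)$ be the set of conjugates of $x$ over $\calK$, and let $m(x) := \#Z(x)$. For $x \ne \alpha$, put
	\[
	n_\frakp(x,\alpha) := \frac{1}{m(x)} \sum_{y \in Z(x)} g_\frakp(y,\alpha),
	\]
where $g_\frakp$ is the dynamical Green function of $f$ at $\frakp$ (see \S\ref{sec:heights}). At a place of good reduction, $m(x)n_\frakp(x,\alpha)$ is the intersection number above $\frakp$ of the curves in $B \times \bbP^1$ defined by $x$ and $\alpha$.

\begin{thm}\label{thm:mult}
Let $f \in \calK(z)$ be non-isotrivial of degree $d \ge 2$, let $\alpha \in \bbP^1(\calK)$, and let $\epsilon > 0$. Then all but finitely many preperiodic points $x \in \bbP^1(\calKbar)$ satisfy
	\[
	|n_\frakp(x,\alpha)| < \epsilon \quad \mbox{for every place } \frakp \mbox{ of } \calK.
	\]
\end{thm}

\begin{cor}\label{cor:log}
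Let $f$ be as above, let $\phi \in \calK(z)$ be nonzero, and let $\mu_\frakp$ be the equilibrium measure of $f$ on the Berkovich line at a place $\frakp$. For every sequence of distinct preperiodic points $x_j$,
	\[
	\lim_{j \to \infty} \frac{1}{m(x_j)} \sum_{y \in Z(x_j)} \log|\phi(y)|_\frakp = \int \log|\phi|_\frakp \, d\mu_\frakp.
	\]
\end{cor}

The equidistribution theorem \cite{BR06,FRL} gives this limit for continuous test functions. Szpiro and Tucker \cite{ST} proved it for logarithmic ones when the average is taken over all solutions of $f^n(y) = y$, rather than over one Galois orbit. The link between such limits and integrality comes from \cite{BIR,ST}.

Our argument resembles that of \cite{Doyle,GNT} in outline. There one first counts the places at which $\alpha$ meets a dynatomic curve, with multiplicity, in terms of the canonical height. One then applies the $abc$-theorem to the iterates $f^n(\alpha)$ to show that a few places cannot account for the whole count. The first step works for each component separately. The second, as used there, bounds multiplicities only in terms of the degree of the whole curve, which says nothing about a component of small degree. We instead apply the $abc$-theorem to $f^n(\alpha)$ with discs in place of points. This gives many univalent inverse branches, along which a failure of Theorem~\ref{thm:mult} can be magnified until it becomes an impossible statement about one complex rational map. Counting inverse branches in this way goes back to Lyubich \cite{Lyubich}. Magnification at a typical parameter was developed by Dujardin \cite{Dujardin} and by Ji and Xie \cite{JXdao}.

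The article is arranged as follows. Section~\ref{sec:prelim} contains the height count and the results we quote. In \S\ref{sec:reduction}, we reduce Theorem~\ref{thm:mult} to the equality of two measures on a compact Riemann surface, and in \S\ref{sec:potential} we study the potential of their difference. The $abc$-theorem is applied in \S\ref{sec:abc}. In \S\ref{sec:julia} we prove the required fact about complex rational maps (Proposition~\ref{prop:basin}) and deduce the results stated above.

\section{Preliminaries}\label{sec:prelim}

Throughout, $f \in \calK(z)$ is non-isotrivial of degree $d \ge 2$.

\subsection{Heights and Green functions}\label{sec:heights}

For each place $\frakp$, fix an extension to $\calKbar$ of the absolute value $|a|_\frakp = e^{-\ord_\frakp a}$. We will also need other absolute values on $\calKbar$, so let $v$ be any one, and let $\|\cdot\|_v$ be the maximum norm. Fix a homogeneous lift $F = (F_0,F_1)$ of $f$ with coefficients in $\calK$. If $X$ and $Y$ are lifts of $x, y \in \bbP^1$, set
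	\begin{align*}
	G_v(X) &:= \lim_{n \to \infty} d^{-n}\log\|F^n(X)\|_v, \qquad \lambda_v(x,y) := -\log\frac{|X \wedge Y|_v}{\|X\|_v\|Y\|_v},\\
	g_v(x,y) &:= -\log|X \wedge Y|_v + G_v(X) + G_v(Y) - \frac{\log|\Res F|_v}{d(d-1)}.
	\end{align*}
The \textbf{Green function} $g_v$ is independent of the lifts and of the coordinate on $\bbP^1$. The usual resultant estimates \cite[Ch.~10]{BR10} give
	\begin{equation}\label{eq:bounds}
	\left|d^{-1}\log\|F(X)\|_v - \log\|X\|_v\right| \le C(v), \qquad |g_v - \lambda_v| \le C(v), \qquad g_v \ge -C(v),
	\end{equation}
where
	\[
	C(v) := c_d\Big(\big|\log\|F\|_v\big| + \big|\log|\Res F|_v\big| + \epsilon_v\Big).
	\]
Here $c_d$ depends only on $d$, and $\epsilon_v$ is $1$ or $0$ according as $v$ is archimedean or not. Fix a finite set $\Sigma$ of places of $\calK$ outside of which $C(\frakp) = 0$. For $\frakp \notin \Sigma$ we have $g_\frakp = \lambda_\frakp \ge 0$, so $n_\frakp(x,\alpha) > 0$ if and only if $x$ meets $\alpha$ at $\frakp$.

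The height $h(x)$ is the degree of $x$, as a function on the curve with function field $\calK(x)$, divided by $m(x)$. The \textbf{canonical height} $\hhat(x) := \lim d^{-n}h(f^n(x))$ differs from $h$ by a bounded function, so preperiodic points have bounded height. If $A \in \calK^2$ is a lift of $\alpha$, then $\hhat(\alpha) = \sum_\frakp G_\frakp(A)$. Baker \cite[Thms.~1.6, 1.9]{Baker09} proved that, since $f$ is non-isotrivial, wandering points have positive canonical height, and there is a place at which $f$ does not have potential good reduction.

We will use the following results from potential theory.

\begin{thm}\label{thm:green}
Consider a rational map of degree at least two over a complete algebraically closed valued field. Let $g$ be its Green function, and let $\mu$ be its equilibrium measure on the Berkovich line (the Riemann sphere, if the field is $\bbC$). For a set $Y$ of $n \ge 2$ points, let $e(Y) := n^{-2}\sum_{x \ne y \in Y} g(x,y)$.
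	\begin{enumerate}
	\item For each $y$, the function $g(\cdot,y)$ is lower semicontinuous and $\int g(x,y)\,d\mu(x) = 0$.
	\item We have $e(Y) \ge -C(\log n)/n$, where $C$ depends only on the map.
	\item If $\#Y_j \to \infty$ and $e(Y_j) \to 0$, then the sets $Y_j$ are equidistributed with respect to $\mu$.
	\item If the field is non-archimedean and the map does not have potential good reduction, then there are $\beta > 0$ and a finite cover of $\bbP^1$ by sets $W_i$ such that $g \ge \beta$ on each $W_i \times W_i$.
	\end{enumerate}
\end{thm}

For (A) and (C), see \cite{BR06} and \cite[Ch.~10]{BR10}. Part (B) is \cite[Thm.~1.1]{Baker06}, and part (D) is proven in \cite[\S 3]{Baker09}.

\subsection{Counting places on a dynatomic curve}

Let $x$ have portrait $(M,N)$, and let $X$ be a lift defined over $\calK(x)$. Then $F^{M+N}(X) = cF^M(X)$ for some $c \in \calK(x)^\times$, and hence
	\begin{equation}\label{eq:preper}
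	G_v(X) = \frac{\log|c|_v}{d^{M+N} - d^M} \quad \mbox{for every } v.
	\end{equation}
Thus, for distinct preperiodic points $x$ and $y$, the function $v \mapsto g_v(x,y)$ is a rational multiple of $\log|a|_v$ for some $a \in \calK(x,y)^\times$. In particular, it obeys every product formula.

Our first lemma is the analogue for one Galois orbit of the count of zeros of dynatomic polynomials in \cite[\S 2.2]{Doyle}.

\begin{lem}\label{lem:count}
Let $\alpha \in \bbP^1(\calK)$ have lift $A \in \calK^2$, and let $x \ne \alpha$ be preperiodic. There are $b \in \calK^\times$ and an integer $\ell \ge 1$ such that
	\begin{equation}\label{eq:count}
	\frac{1}{m(x)}\sum_{y \in Z(x)} g_v(y,\alpha) = \frac{1}{\ell}\log|b|_v + G_v(A) \quad \mbox{for every } v.
	\end{equation}
In particular, $\sum_\frakp n_\frakp(x,\alpha) = \hhat(\alpha)$.
\end{lem}

\begin{proof}
Use the conjugates of $X$ as lifts of the points of $Z(x)$. By \eqref{eq:preper}, the left side of \eqref{eq:count} minus $G_v(A)$ is a rational combination of the logarithmic absolute values of $\Res F$ and of the norms to $\calK$ of $c$ and $X \wedge A$. This gives \eqref{eq:count}, and the product formula gives the last claim.
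\end{proof}

\begin{lem}\label{lem:degree}
For each $m$, only finitely many preperiodic points $x$ have $m(x) \le m$.
\end{lem}

\begin{proof}
We follow the argument of \cite{Baker09}. Choose a place at which $f$ does not have potential good reduction, and take the cover $W_1,\ldots,W_r$ of Theorem~\ref{thm:green}(D) there. Suppose $m(x) \le m$. Some $W_i$ contains a subset $Y$ of the forward orbit of $x$ whose size $n$ is at least $1/r$ times that of the orbit. If $n \ge 2$, the product formula gives
	\[
	\sum_\frakp \sum_{\sigma} e_\frakp(\sigma Y) = 0,
	\]
where $\sigma$ runs over the $\calK$-embeddings of $\calK(x)$ into $\calKbar$. One term is at least $\beta/2$. The terms with $\frakp \notin \Sigma$ are nonnegative, and the remaining ones, of which there are at most $m\,\#\Sigma$, are at least $-C(\log n)/n$. So $n$ is bounded. Only finitely many points have orbits of bounded size.
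\end{proof}

\begin{lem}\label{lem:lower}
Let $x_j$ be distinct preperiodic points, and let $\alpha \in \bbP^1(\calK)$. Then $\liminf_j n_\frakp(x_j,\alpha) \ge 0$ for every $\frakp \in \Sigma$.
\end{lem}

\begin{proof}
We have $m(x_j) \to \infty$ by Lemma~\ref{lem:degree}, and $\sum_\frakp e_\frakp(Z(x_j)) = 0$ by the product formula. The terms with $\frakp \notin \Sigma$ are nonnegative, so Theorem~\ref{thm:green}(B) forces each term to tend to zero. Now apply parts (C) and (A) of that theorem.
\end{proof}

\subsection{The $abc$-theorem}

We need the theorem of Mason and Stothers \cite{Mason,Stothers} with all values allowed at once. In this form it is the Riemann--Hurwitz formula; see \cite{Silverman}.

\begin{thm}\label{thm:abc}
Let $A : B \to \bbP^1$ have degree $D \ge 1$, and let $g_B$ be the genus of $B$. Then
	\[
	\sum_{a \in \bbP^1(K)} \left(D - \#A^{-1}(a)\right) = 2D + 2g_B - 2.
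	\]
\end{thm}

Keeping only the terms $a = 0, 1, \infty$ gives the usual $abc$-inequality.

\section{Reduction to a complex family}\label{sec:reduction}

Suppose that Theorem~\ref{thm:mult} is false. Then there are $\epsilon > 0$, distinct preperiodic points $x_j \ne \alpha$, and places $\frakp_j$ with $|n_{\frakp_j}(x_j,\alpha)| \ge \epsilon$. By Lemma~\ref{lem:lower}, we may assume that
	\begin{equation}\label{eq:fail}
	n_{\frakp_j}(x_j,\alpha) \ge \epsilon \quad \mbox{for all } j.
	\end{equation}
Lemmas~\ref{lem:count} and \ref{lem:lower} then give $\hhat(\alpha) \ge \epsilon$, so $\alpha$ is wandering. We change coordinates so that $\alpha = 0$, choose $F$ and $\Sigma$ in the new coordinate, and write $Z_j := Z(x_j)$ and $m_j := m(x_j)$. Recall that $m_j \to \infty$. We keep these assumptions until \S\ref{sec:conclusion}, and we pass to subsequences freely.

\subsection{Choosing an embedding}

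When $K = \bbC$, put $B^\circ := B(\bbC) \setminus \Sigma$. For $t \in B^\circ$, the specialization $f_t$ is a complex rational map of degree $d$. We write $G_t$, $g_t$, $\mu_t$, and $J_t$ for its escape rate, Green function, equilibrium measure, and Julia set. We regard $Z_j$ as an irreducible curve in $B \times \bbP^1$. Its fiber $Z_j(t)$ consists of $m_j$ preperiodic points of $f_t$, counted with multiplicity.

\begin{prop}\label{prop:embed}
We may assume that $K = \bbC$ and that, for Lebesgue almost every $t \in B^\circ$, the sets $Z_j(t)$ are equidistributed with respect to $\mu_t$.
\end{prop}

\begin{proof}
Let $K_0 \subset K$ be a finitely generated field over which $B$ and $F$ are defined. Preperiodic points are algebraic over $K_0(B)$. Passing between $\overline{K_0}$ and a larger algebraically closed constant field changes neither their Galois orbits nor the nonzero numbers $n_\frakp$. So we may assume that $K = \overline{K_0}$.

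We use Moriwaki's product formula \cite{Moriwaki}. Choose a transcendence basis $s_1,\ldots,s_r$ of $K_0$ over $\bbQ$ and a nonconstant $s_0 \in K_0(B)$. Consider the following weighted absolute values on $\bbQ(s_0,\ldots,s_r)$:
	\begin{itemize}
	\item $a \mapsto |a(\xi)|$, where $\xi \in \bbC^{r+1}$ has algebraically independent coordinates, weighted by the product of the Fubini--Study probability measures;
	\item the Gauss norm at each prime number, with weight $1$; and
	\item $e^{-\ord_P}$ for each nonconstant irreducible $P \in \bbZ[s_0,\ldots,s_r]$, up to sign, with weight $\int \log|P(\xi)|\,d\xi$.
	\end{itemize}
The last weight is nonnegative: in one variable $\int \log|\xi - a|\,d\xi = \frac12\log(1+|a|^2) \ge 0$, so the weight is at least $\log|c|$ for some nonzero coefficient $c$ of $P$. By unique factorization, $\int \log|a|_v\,dv = 0$ for all $a \ne 0$. Averaging over the extensions of each absolute value, we get a measure space of absolute values on $\calKbar$ with the same property.

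By the remark after \eqref{eq:preper}, $\int e_v(Z_j)\,dv = 0$. By \eqref{eq:bounds}, $e_v(Z_j) \ge -C(v)$, and $C(v)$ is integrable. Also, $\liminf_j e_v(Z_j) \ge 0$ for each $v$ by Theorem~\ref{thm:green}(B). Dominated convergence, applied to the negative parts, now gives
	\[
	\int |e_v(Z_j)|\,dv \to 0.
	\]
An archimedean $v$ determines an embedding $\iota : K \to \bbC$ and a point $t$ of the complex curve $B^\iota$, and $e_v(Z_j) = e_t(Z_j^\iota(t))$. Given $\iota$, the point $t$ is distributed according to the normalized pullback by $s_0$ of the Fubini--Study measure. By Fubini's theorem, after passing to a subsequence there is an embedding $\iota_0 : K_0 \to \bbC$ such that the average of $\int |e_t(Z_j^\iota(t))|\,dt$ over the extensions $\iota$ of $\iota_0$ tends to zero. For each $j$, choose an extension $\iota_j$ for which this integral is at most the average.

Replace $B$ and $f$ by $B^{\iota_0}$ and $f^{\iota_0}$, and replace $Z_j$ and $\frakp_j$ by their images under $\iota_j$. This preserves $m_j$, $\hhat(\alpha)$, and \eqref{eq:fail}. Along a further subsequence, $e_t(Z_j(t)) \to 0$ for almost every $t$, and Theorem~\ref{thm:green}(C) applies.
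\end{proof}

\subsection{Two measures on $B(\bbC)$}

We normalize $dd^c$ so that $dd^c\log|z| = \delta_0$, and we let $\omega$ be the Fubini--Study form of mass one. Let $A_n := f^n(\alpha)$, regarded as a map $B \to \bbP^1$. Its degree is $d^n\hhat(\alpha) + O(1)$. Define
	\[
	w(t) := G_t(0,1), \qquad u_j(t) := \frac{1}{m_j}\sum_{y \in Z_j(t)} g_t(y,0), \qquad \nu_j := \sum_\frakp n_\frakp(x_j,\alpha)\,\delta_\frakp.
	\]
The function $w$ is continuous and subharmonic on $B^\circ$. The first assertion of the next lemma is standard; see \cite{DeMarco}.

\begin{lem}\label{lem:laplacian}
The measures $d^{-n}A_n^*\omega$ converge weakly on $B(\bbC)$ to a measure $\mu_\alpha$ of mass $\hhat(\alpha)$ which has no atoms and equals $dd^cw$ on $B^\circ$. Moreover, $dd^cu_j = \mu_\alpha - \nu_j$ on $B(\bbC)$.
\end{lem}

\begin{proof}
Let $w_n(t) := d^{-n}\log\|F_t^n(0,1)\|$, with the Euclidean norm. Then
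	\[
	dd^cw_n = d^{-n}A_n^*\omega - \sum_\frakp d^{-n}\log\|F^n(0,1)\|_\frakp\,\delta_\frakp.
	\]
By \eqref{eq:bounds}, $w_n \to w$ locally uniformly on $B^\circ$, and $|w - w_n| = O(d^{-n}\log|1/t|)$ in a local coordinate $t$ centered at $\frakp \in \Sigma$. Hence $d^{-n}A_n^*\omega$ converges to
	\[
	\mu_\alpha := dd^cw + \sum_\frakp G_\frakp(0,1)\,\delta_\frakp.
	\]
The same estimate gives $w(t)/\log|1/t| \to G_\frakp(0,1)$, so $\mu_\alpha$ has no atom at $\frakp$. It has none in $B^\circ$ because $w$ is continuous there. Finally, the computation that proves \eqref{eq:count} also gives $u_j = \ell^{-1}\log|b| + w$ away from finitely many points. Since $dd^c\log|b| = -\sum_\frakp \log|b|_\frakp\,\delta_\frakp$, the last claim follows from \eqref{eq:count}.
\end{proof}

By Lemmas~\ref{lem:count} and \ref{lem:lower}, the signed measure $\nu_j$ has mass $\hhat(\alpha)$, and its negative part tends to zero. We may therefore assume that $\nu_j$ converges weakly to a positive measure $\nu$ of mass $\hhat(\alpha)$, and that $\frakp_j$ converges in $B(\bbC)$. By \eqref{eq:fail}, $\nu$ has an atom. Hence
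	\begin{equation}\label{eq:neq}
	\nu \ne \mu_\alpha.
	\end{equation}
The rest of the proof derives a contradiction from \eqref{eq:neq}.

\section{The limiting potential}\label{sec:potential}

We now pass to the limit in the functions $u_j$. The main point is that the curves $Z_j$ can come very close to $\alpha$ only on a set of small $\mu_\alpha$-measure. Let $\psi \ge 0$ be a smooth function with compact support in $B^\circ$. Constants in the next two lemmas may depend on $\psi$, but not on $j$.

\begin{lem}\label{lem:tail}
There are $C, \kappa > 0$ such that, for all $j$ and all $r \ge 1$,
	\[
	\int \psi(t) \cdot \#\{y \in Z_j(t) : |y| \le e^{-r}\}\,d\mu_\alpha(t) \le Cm_je^{-\kappa r}.
	\]
\end{lem}

\begin{proof}
The function $G_t(z,1) - \log\|(z,1)\|$ has the form $\sum_n d^{-n}\chi_t(f_t^n(z))$, where $\chi_t$ and $f_t$ are Lipschitz uniformly for $t \in \supp\psi$. It is therefore uniformly H\"older continuous in $z$, with some exponent $\kappa > 0$.

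Let $Y$ be the normalization of $Z_j$, with projections $t : Y \to B$ and $z : Y \to \bbP^1$. These have degrees $m_j$ and $m_jh(x_j) \le Cm_j$. On the open set of $Y$ where $t \in B^\circ$ and $z \ne \infty$, the function $G_t(z,1)$ is continuous. By \eqref{eq:preper}, it is a multiple of the logarithm of the modulus of a rational function, so it is harmonic. Thus
	\[
	\Delta := G_t(0,1) - G_t(z,1)
	\]
satisfies $dd^c\Delta = t^*\mu_\alpha$ there.

Fix a smooth function $\theta_0 \ge 0$ on $\bbC$ which equals $1$ for $|z| \le 1$ and $0$ for $|z| \ge 2$, and let $\theta := \psi(t)\theta_0(e^rz)$. The integral in the statement is at most
	\[
	\int_Y \theta \; t^*\mu_\alpha = \int_Y \Delta \; dd^c\theta.
	\]
On the support of $\theta$ we have $|\Delta| \le Ce^{-\kappa r}$. If $\omega_B$ is an area form on $B$, then
	\[
	|dd^c\theta| \le C\big(t^*\omega_B + (e^rz)^*\omega\big),
	\]
and the right side has total mass at most $C'm_j$.
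\end{proof}

\begin{lem}\label{lem:limsup}
We have $\limsup_j \int \psi u_j\,d\mu_\alpha \le 0$.
\end{lem}

\begin{proof}
For a continuous function $\chi$ with compact support in $B^\circ \times \bbP^1$, set
	\[
	\chi_j(t) := \frac{1}{m_j}\sum_{y \in Z_j(t)} \chi(t,y), \qquad \chi_\infty(t) := \int \chi(t,y)\,d\mu_t(y).
	\]
These functions are continuous. We claim that $\int \chi_j\,d\mu_\alpha \to \int \chi_\infty\,d\mu_\alpha$. By uniform approximation, we may assume that $\chi$ is smooth. Proposition~\ref{prop:embed} gives $\chi_j \to \chi_\infty$ in $L^1(B)$. The measures $dd^c\chi_j$ have bounded mass, because $Z_j$ has area at most $Cm_j$. Hence they converge weakly to $dd^c\chi_\infty$. Since $w$ is continuous,
	\[
	\int \chi_j\,d\mu_\alpha = \int w\,dd^c\chi_j \to \int w\,dd^c\chi_\infty = \int \chi_\infty\,d\mu_\alpha,
	\]
as claimed.

Apply this to $\chi(t,y) = \psi(t)\min\{g_t(y,0),R\}$, for which $\chi_\infty \le 0$ by Theorem~\ref{thm:green}(A). For $t \in \supp\psi$ we have $g_t(y,0) \le \log^+|1/y| + C$. Integrating the bound of Lemma~\ref{lem:tail} over $r \ge R - C$ shows that, for large $R$,
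	\[
	\int (\psi u_j - \chi_j)\,d\mu_\alpha \le C'e^{-\kappa R}.
	\]
Now let $j \to \infty$, and then $R \to \infty$.
\end{proof}

Let $\calA$ be the open set of $t \in B^\circ$ such that $0$ lies in the basin of an attracting cycle of $f_t$. (We include superattracting cycles.)

\begin{prop}\label{prop:u}
There is a function $u \in L^1(B)$ with $dd^cu = \mu_\alpha - \nu$ such that
	\begin{enumerate}
	\item $u \ge 0$ on $B^\circ$;
	\item $u = 0$ almost everywhere with respect to $\mu_\alpha$; and
	\item $u = 0$ Lebesgue almost everywhere on $\calA$.
	\end{enumerate}
Here $u$ is defined pointwise on $B^\circ$ as the sum of $w$ and a superharmonic function.
\end{prop}

\begin{proof}
Let $\mathfrak{g}(t,s)$ be a Green function of $B(\bbC)$, with singularity $\log|t-s|$. By Lemma~\ref{lem:laplacian}, there are constants $c_j$ with
	\[
	u_j = c_j + p_j, \qquad p_j(t) := \int \mathfrak{g}(t,s)\,d(\mu_\alpha - \nu_j)(s).
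	\]
Define $p$ in the same way using $\nu$. Then $p_j \to p$ in $L^1(B)$, and we may assume convergence almost everywhere. The measure $\psi\mu_\alpha$ has a continuous potential, since $\mu_\alpha$ has one on $B^\circ$. By Fubini's theorem, $\int \psi p_j\,d\mu_\alpha \to \int \psi p\,d\mu_\alpha$, and this limit is finite.

Taking $\psi$ with $\int \psi\,d\mu_\alpha > 0$ in Lemma~\ref{lem:limsup} shows that $c_j$ is bounded above. By Proposition~\ref{prop:embed} and Theorem~\ref{thm:green}(A), $\liminf_j u_j(t) \ge 0$ for almost every $t$, so $c_j$ is bounded below. Assume that $c_j \to c$, and let $u := c + p$. Then $u \ge 0$ almost everywhere. At each point of $B^\circ$, the value of $u$ is the limit of its averages over small discs, so (A) holds. Lemma~\ref{lem:limsup} gives $\int \psi u\,d\mu_\alpha \le 0$ for every $\psi$, which proves (B).

For all but countably many $t$, the point $0$ is not preperiodic for $f_t$. If such a $t$ lies in $\calA$, then $0$ is not a limit of preperiodic points of $f_t$. Indeed, the orbit of $0$ enters a neighborhood of the attracting cycle which contains no preperiodic points other than the cycle. Thus $g_t(\cdot,0)$ is continuous on the closure of the set of preperiodic points. By Proposition~\ref{prop:embed}, for almost every $t \in \calA$ we get $u_j(t) \to \int g_t(y,0)\,d\mu_t(y) = 0$. This proves (C).
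\end{proof}

\section{Inverse branches of the iterates $f^n(\alpha)$}\label{sec:abc}

We now transfer $u$ from $B$ to the dynamical plane of a single map $f_{t_0}$. For an open disc $V \subset \bbP^1(\bbC)$, let $\calI_n(V)$ be the set of holomorphic maps $\zeta : V \to B$ with $A_n \circ \zeta = \id$. These maps are univalent and have disjoint images.

For each $N \ge 2$, fix a finite cover $\calV_N$ of the sphere by discs of spherical radius $1/N$, such that no point lies in more than $b_0$ of them, with $b_0$ independent of $N$. For each such disc $V$, fix a smooth probability measure $\omega_V$ with compact support in $V$, and put
	\[
	\mu_{V,n} := d^{-n}\sum_{\zeta \in \calI_n(V)} \zeta_*\omega_V \le d^{-n}A_n^*\omega_V.
	\]
Since $\omega_V - \omega$ has a bounded potential, $d^{-n}A_n^*\omega_V \to \mu_\alpha$. By a diagonal argument, we may restrict $n$ to an infinite set along which
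	\[
	\mu_{V,n} \to \eta_V\,\mu_\alpha \quad \mbox{for every } V,
	\]
where $\eta_V$ is a measurable function with $0 \le \eta_V \le 1$.

\begin{lem}\label{lem:abc}
For $\mu_\alpha$-almost every $t \in B^\circ$, some disc $V \in \bigcup_N \calV_N$ meets $J_t$ and has $\eta_V(t) > 0$.
\end{lem}

\begin{proof}
Let $D_n := \deg A_n$. If a component of $A_n^{-1}(V)$ has degree $\delta \ge 2$ over $V$, then by Riemann--Hurwitz it contains at least $\delta - 1 \ge \delta/2$ critical points, counted with multiplicity. The components of degree one correspond to the elements of $\calI_n(V)$. Therefore
	\[
	D_n - \#\calI_n(V) \le 2\sum_{a \in V}\left(D_n - \#A_n^{-1}(a)\right).
	\]
Sum over $V \in \calV_N$, apply Theorem~\ref{thm:abc}, divide by $d^n$, and let $n \to \infty$. We obtain
	\begin{equation}\label{eq:defect}
	\sum_{V \in \calV_N} \int (1 - \eta_V)\,d\mu_\alpha \le 4b_0\,\hhat(\alpha).
	\end{equation}
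Let $q_N(t)$ be the number of discs in $\calV_N$ that meet $J_t$. Since $J_t$ is infinite, $q_N(t) \to \infty$ for every $t \in B^\circ$. If $E$ is the set on which the conclusion fails, then \eqref{eq:defect} bounds $\int_E q_N\,d\mu_\alpha$ independently of $N$. By Fatou's lemma, $\mu_\alpha(E) = 0$.
\end{proof}

\begin{lem}\label{lem:window}
There are $t_0 \in B^\circ$, a number $\rho > 0$, a disc $V'$ meeting $J_{t_0}$, integers $n_i$, and univalent maps $\zeta_i : V' \to B^\circ$ such that
	\begin{enumerate}
	\item $A_{n_i} \circ \zeta_i = \id$, and $\zeta_i \to t_0$ uniformly; and
	\item the signed measure $\tau := \mu_\alpha - \nu - \rho\mu_\alpha$ satisfies $d^{n_i}|\tau|(\zeta_i(V')) \to 0$.
	\end{enumerate}
\end{lem}

\begin{proof}
Write $\mu_\alpha - \nu = \eta\,\mu_\alpha + \sigma$ with $\sigma$ singular with respect to $\mu_\alpha$. Then $\sigma \le 0$. The measure $\mu_\alpha - \nu$ has total mass zero and is nonzero by \eqref{eq:neq}, so $\eta > 0$ on a set of positive $\mu_\alpha$-measure.

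By Lemma~\ref{lem:abc} and the Lebesgue--Besicovitch differentiation theorem, we can choose $t_0 \in B^\circ \cap \supp\mu_\alpha$, a disc $V$ meeting $J_{t_0}$, and $c > 0$ with the following properties. We have $\rho := \eta(t_0) > 0$, and the coordinate discs $O_r$ of radius $r$ about $t_0$ satisfy
	\[
	|\tau|(O_r) = o(\mu_\alpha(O_r)) \quad \mbox{and} \quad \int_{O_r} \eta_V\,d\mu_\alpha > 2c\,\mu_\alpha(O_r) \qquad \mbox{as } r \to 0.
	\]
Choose a disc $V' \Subset V$ which contains $\supp\omega_V$ and meets $J_{t_0}$.

For each $\delta > 0$, the number of $\zeta \in \calI_n(V)$ for which $\zeta(V')$ has diameter greater than $\delta$ is bounded independently of $n$. To see this, note that the sets $\zeta(V)$ are disjoint, so all but boundedly many have area less than any given constant. If this area is small, the length--area inequality gives a circle in $V$ around $V'$ whose image is a short Jordan curve. The image of $V'$ lies on the side of this curve which has small area, and so has small diameter.

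Fix a small $r$, and choose $r' < r$ with $\int_{O_{r'}} \eta_V\,d\mu_\alpha > 2c\,\mu_\alpha(O_r)$. For large $n$ we have $\mu_{V,n}(O_{r'}) > 2c\,\mu_\alpha(O_r)$, so more than $2c\,\mu_\alpha(O_r)d^n$ of the sets $\zeta(V')$ meet $O_{r'}$. By the previous paragraph, at least $c\,\mu_\alpha(O_r)d^n$ of them lie in $O_r$ once $n$ is large. They are disjoint, so one of them satisfies
	\[
	d^n|\tau|(\zeta(V')) \le \frac{|\tau|(O_r)}{c\,\mu_\alpha(O_r)}.
	\]
Letting $r \to 0$ completes the proof.
\end{proof}

\begin{prop}\label{prop:U}
There are $t_0 \in B^\circ$, a disc $V'$ meeting $J_{t_0}$, and a continuous function $U \ge 0$ on $V'$ such that $dd^cU = \mu_{t_0}$, and such that $U$ vanishes on $J_{t_0}$ and on the basins of all attracting cycles of $f_{t_0}$.
\end{prop}

\begin{proof}
Take the data of Lemma~\ref{lem:window}, and identify $V'$ with the unit disc. Let $X(z)$ be a nowhere vanishing holomorphic lift to $\bbC^2$ of the inclusion $V' \subset \bbP^1$. Put
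	\[
	H_i(z) := G_{\zeta_i(z)}(X(z)), \qquad H(z) := G_{t_0}(X(z)), \qquad U_i := \rho^{-1}d^{n_i}\,u \circ \zeta_i.
	\]
Then $H_i \to H$ locally uniformly, and $dd^cH = \mu_{t_0}$. For $t = \zeta_i(z)$, the vector $F_t^{n_i}(0,1)$ is another lift of $z$, so $d^{n_i}w \circ \zeta_i - H_i$ is harmonic. Therefore
	\[
	\mu_i := dd^cH_i = d^{n_i}\zeta_i^*\mu_\alpha, \qquad dd^cU_i = \mu_i + \tau_i,
	\]
where the total variation of $\tau_i := \rho^{-1}d^{n_i}\zeta_i^*\tau$ tends to zero.

Let $P_i$ be the logarithmic potential of $\tau_i$. Outside a polar set, which is null for $\mu_i$, we have
	\[
	U_i = H_i + P_i + h_i
	\]
with $h_i$ harmonic. Let $\chi \ge 0$ be continuous with compact support in $V'$. The measures $\chi\mu_i$ have uniformly bounded potentials on $V'$, because the $H_i$ are locally uniformly bounded. Hence $\int \chi|P_i|\,d\mu_i \to 0$ by Fubini's theorem. Also, $P_i \to 0$ in $L^1(V')$.

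By Proposition~\ref{prop:u}(A) and the mean value property, the $h_i$ are locally uniformly bounded below. By Proposition~\ref{prop:u}(B), $\int \chi U_i\,d\mu_i = 0$, so the integrals $\int \chi h_i\,d\mu_i$ are bounded. Choose $\chi$ with $\int \chi\,d\mu_{t_0} > 0$. Harnack's inequality then shows that the $h_i$ are locally uniformly bounded, and we may assume that they converge to a harmonic function $h_\infty$.

Set $U := H + h_\infty$. This function is continuous, $dd^cU = \mu_{t_0}$, and $U_i \to U$ in $L^1_{\mathrm{loc}}$, so $U \ge 0$. For every $\chi$,
	\[
	\int \chi U\,d\mu_{t_0} = \lim_i \int \chi U_i\,d\mu_i = 0.
	\]
Thus $U$ vanishes on $V' \cap \supp\mu_{t_0} = V' \cap J_{t_0}$.

Finally, let $Q \subset V'$ be a closed disc in an attracting basin of $f_{t_0}$. Then $Q$ lies in an attracting basin of $f_t$ for all $t$ near $t_0$. Since $f_t^{n_i}(0) = z$ when $t = \zeta_i(z)$, we have $\zeta_i(Q) \subset \calA$ for large $i$. By Proposition~\ref{prop:u}(C), $U_i = 0$ almost everywhere on $Q$, and so $U = 0$ on $Q$.
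\end{proof}

\section{Potentials that vanish on a Julia set}\label{sec:julia}

\subsection{Attracting basins}

For a polynomial, the escape rate is a nonnegative potential of the equilibrium measure which vanishes on the Julia set, and it is positive on the basin of infinity. We show that any local potential of this kind is positive somewhere in an attracting basin. This is a local variant of the theorem of Lopes \cite{Lopes} characterizing polynomials by their equilibrium measures. Besides standard facts from \cite{Milnor}, we use a theorem of Eremenko and van Strien \cite{EvS}: if a nonempty relatively open subset of a Julia set lies in a smooth curve, then the whole Julia set lies in a circle.

\begin{prop}\label{prop:basin}
Let $R \in \bbC(z)$ have degree $d \ge 2$, Julia set $J$, and equilibrium measure $\mu$. Let $V$ be an open set meeting $J$, and let $U \ge 0$ be a continuous function on $V$ with $dd^cU = \mu$ and $U = 0$ on $V \cap J$. Then $U$ is positive at some point in the basin of an attracting cycle of $R$.
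\end{prop}

\begin{proof}
If $J$ lies in a circle, let $s$ be the reflection in that circle. The rational maps $s \circ R \circ s$ and $R$ agree on $J$, so $s$ commutes with $R$. If $J$ does not lie in a circle, let $s$ be the identity. Call a germ of a function at a point of $J$ \emph{admissible} if it is continuous, nonnegative, and $s$-invariant, vanishes on $J$, and has $dd^c$ equal to $\mu$.

We first show that there is exactly one admissible germ at each $y \in J$. The difference of two such germs is a harmonic function vanishing on $J$. Suppose that it is nonzero. Its zero set near $y$ is a finite union of analytic arcs, and $J$ is perfect, so $J$ lies in a circle by \cite{EvS}. The difference then vanishes on an arc of that circle, and so is odd under $s$ by the reflection principle. It is also even, which is a contradiction. This proves uniqueness.

At points of $V \cap J$, the germ of $(U + U \circ s)/2$ is admissible. For a general $y \in J$, choose $z \in V \cap J$ and $n$ with $R^n(z) = y$, and let $\delta$ be the local degree of $R^n$ at $z$. Sum the admissible germ at $z$ over the local fibers of $R^n$ and multiply by $d^n/\delta$. Since $R^*\mu = d\mu$, the result is admissible at $y$.

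By uniqueness, these germs glue to a continuous function $G \ge 0$ on an open neighborhood $\calN$ of $J$, harmonic on $\calN \setminus J$. Uniqueness also gives
	\begin{equation}\label{eq:functional}
	G \circ R = d \cdot G
	\end{equation}
on a smaller neighborhood $\calN_1 \Subset \calN$ of $J$. Since $G$ is bounded on $\calN_1$, it vanishes at every point whose whole forward orbit lies in $\calN_1$.

Let $\calD$ be the set of Fatou components which contain points arbitrarily close to $J$ at which $G > 0$. By the maximum principle, $G$ vanishes on each Fatou component contained in $\calN$. Only finitely many components are not contained in $\calN$, so $\calD$ is finite. By \eqref{eq:functional}, every component of the preimage of a member of $\calD$ belongs to $\calD$. It follows that $R$ permutes $\calD$, and that each $D \in \calD$ is completely invariant under some iterate $R^p$. In particular, $R^p$ is not injective on $D$, so $D$ is an attracting or a parabolic basin.

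Suppose that $D \in \calD$ is parabolic, with parabolic point $q$. Choose $z_i \in D$ with $G(z_i) > 0$ and $z_i \to y \in J$. Let $Q \subset D$ be a compact, connected, smoothly bounded set containing $D \setminus \calN$, and let $E$ be the component of $\bbP^1 \setminus Q$ containing $y$. Then $E$ is a Jordan domain with $\partial E \subset D$. The set $E \cap D$ is connected, since each of its points can be joined within it to a collar of $\partial E$. On this set $G$ is harmonic, nonnegative, and not identically zero, so it is positive.

On the other hand, the preimages of $q$ are dense in $J$, so there are $z \in E$ and $n$ with $R^{pn}(z) = q$. An attracting petal provides points of $D$ whose $R^p$-orbits stay as close to $q$ as we wish. Their preimages under $R^{pn}$ near $z$ lie in $E \cap D$, by complete invariance, and have forward orbits contained in $\calN_1$. So $G$ vanishes at these preimages, a contradiction. Thus every member of $\calD$ is an attracting basin.

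Finally, let $y \in V \cap J$. Every neighborhood of $y$ has positive $\mu$-measure, so there are points $z_i \to y$ with $G(z_i) > 0$. They lie in finitely many Fatou components, so we may assume that they all lie in one member of $\calD$. Near $y$ we have $G = (U + U \circ s)/2$. Hence, for large $i$, $U$ is positive at $z_i$ or at $s(z_i)$, and both points lie in attracting basins.
\end{proof}

\subsection{Conclusion}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Assuming that the theorem is false, we constructed in Proposition~\ref{prop:U} a function $U$ which vanishes on all attracting basins of $f_{t_0}$ and satisfies the hypotheses of Proposition~\ref{prop:basin} with $R = f_{t_0}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:log}]
A finite extension of $\calK$ splits each $Z(x_j)$ into Galois orbits of preperiodic points, so we may assume that the zeros and poles of $\phi$ lie in $\bbP^1(\calK)$. By the definition of $g_\frakp$, there is a constant $c$ with
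	\[
	\log|\phi|_\frakp = c - \sum_a \ord_a(\phi)\,g_\frakp(\cdot,a).
	\]
The integral of this function is $c$ by Theorem~\ref{thm:green}(A), and its averages over $Z(x_j)$ tend to $c$ by Theorem~\ref{thm:mult}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\alpha$ is wandering, $\hhat(\alpha) > 0$. Suppose that a preperiodic point $x$ meets $\alpha$ at no more than $s$ places. Then at most $s + \#\Sigma$ of the numbers $n_\frakp(x,\alpha)$ are nonzero, and by Lemma~\ref{lem:count} their sum is $\hhat(\alpha)$. One of them therefore exceeds $\hhat(\alpha)/(s + \#\Sigma + 1)$. By Theorem~\ref{thm:mult}, this happens for only finitely many $x$.
\end{proof}

\end{document}
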